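# Uniqueness in Calderón's problem for time-dependent heat and Schrödinger equations from one boundary patch

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the inverse boundary value problem for $c\rho\,\partial_tu-\operatorname{div}(\gamma\nabla u)+qu=0$ in a bounded domain of $\mathbb R^n$, $n\ge3$. Here $c=1$ gives the heat equation and $c=\pm i$ the Schrödinger equation. The unknown coefficients depend on space and time, and are of Gevrey order $3/2$ in time. We prove that the Dirichlet-to-Neumann map on any open part of the boundary determines them up to the Liouville gauge. In particular, it determines a time-dependent thermal conductivity and heat capacity simultaneously. No geometric condition is imposed on the domain, the patch or the diffusivity, and $\rho$ and $q$ need only be bounded in space.

## 1. Introduction

This paper concerns the recovery of a medium that changes while it is being measured. In a body $\Omega\subset\mathbb R^n$, consider

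$$c\rho(x,t)\,\partial_tu-\operatorname{div}(\gamma(x,t)\nabla u)+q(x,t)u=0\quad\text{in }\Omega\times(0,T),\tag{1.1}$$

where $c$ is a known constant with $|c|=1$ and $\operatorname{Re}c\ge0$. One prescribes $u$ on an open portion $\Sigma$ of $\partial\Omega$, with zero data elsewhere, and records the flux on $\Sigma$. The question is whether these data determine the coefficients.

For time-independent coefficients the problem reduces to a spectral one; see Canuto and Kavian [3] and Katchalov, Kurylev, Lassas and Mandache [15]. That reduction is lost when the coefficients depend on time. If the leading coefficients are constant, time-dependent potentials can be recovered with exponential or geometrical optics solutions. We refer to Isakov [14] and Choulli and Kian [4] for the heat equation, and to Eskin [8] and Choulli, Kian and Soccorsi [5] for the Schrödinger equation. These results use the whole boundary or a geometrically prescribed part of it. For an arbitrary patch, Feizmohammadi, Kian and Uhlmann [10] proved injectivity of the *linearized* map for the heat equation.

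Less is known about time-dependent leading coefficients. Elayyan and Isakov [7] determined moving inclusions. Feizmohammadi [9] determined smooth $\gamma$ and $\rho$ from full boundary data, under an assumption on the diffusivity $\gamma/\rho$ that provides exponential solutions. To our knowledge, two problems have remained open: uniqueness for an unrestricted time-dependent diffusivity, even with full data, and uniqueness for a time-dependent potential from an arbitrary patch.

We solve both for coefficients of Gevrey order $3/2$ in time. This class contains the analytic functions but is not quasi-analytic, so it allows perturbations that switch on and off. The case of merely $C^\infty$ dependence on time is not settled here, and we do not treat $n=2$ or stability.

The starting point is the method of Foschiatti, Gaburro and Sincich [12], which builds on Alessandrini and Vessella [1]. They enlarge the domain and encode the data in a misfit between two Green functions with exterior poles. The misfit solves one equation in each pole. The poles are then moved inwards by unique continuation, and the coefficients are read from the singularity that forms as the poles meet.

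In [12] the poles stay in the region that has already been recovered. The OpenAI preprint [16], on the smooth anisotropic elliptic problem, goes beyond that region. It glues the two Green functions into a mixed kernel, continues this kernel to shrinking spheres about the diagonal, and estimates it through degree-raising operators on spherical harmonics. We owe this plan to [16], but use none of its theorems.

Our contribution is to carry out the plan when the "potential" is the unbounded operator $c(\rho/\gamma)\partial_t$. The kernel then takes values in a scale of spaces of ultradistributions in time, as in Ovsyannikov's method [17]. Each continuation step costs regularity, and infinitely many steps are needed. We give a quantitative continuation whose losses are summable, modelled on Ehrenpreis's proof of the Hartogs theorem [6]. We then prove a Carleman estimate for the pair $(\Delta_x,\Delta_y)$ that is strong enough to absorb the time derivatives. For the related role of Gevrey regularity in unique continuation, see [11].

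Section 2 contains the assumptions and the main result. Section 3 states the technical tools and deduces the result from them. Section 4 proves the tools.

## 2. The misfit functional and the main result

### 2.1. Assumptions on the domain

Let $\Omega\subset\mathbb R^n$, $n\ge3$, be a bounded connected open set with smooth boundary and outer normal $\nu$. Let $\Sigma\subset\partial\Omega$ be nonempty and relatively open, and let $T>0$. Pushing part of $\Sigma$ outwards, we obtain a smooth bounded domain $\widetilde\Omega\supset\Omega$ such that $D_0=\widetilde\Omega\setminus\overline\Omega$ is nonempty and connected, and $\partial\Omega\cap\widetilde\Omega\Subset\Sigma$.

### 2.2. A-priori information on the coefficients

Let $\mathcal G^m$ consist of the functions $b\in C^\infty([0,T];W^{m,\infty}(\Omega))$ for which there is $C$ with

$$\|\partial_t^kb(t)\|_{W^{m,\infty}(\Omega)}\le C^{k+1}(k!)^{3/2}\qquad(k\ge0,\ 0\le t\le T).$$

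We call $(\gamma,\rho,q)$ *admissible* if $\gamma\in\mathcal G^2$, $\rho,q\in\mathcal G^0$, and $\gamma,\rho$ are real with a positive lower bound. The substitution $v=\gamma^{1/2}u$ turns (1.1) into

$$-\Delta v+Vv=0,\qquad V=c\beta\,\partial_t+Q,\tag{2.1}$$

where

$$\beta=\frac\rho\gamma,\qquad Q=\frac q\gamma+\frac{\Delta\gamma^{1/2}}{\gamma^{1/2}}-\frac{c\rho\,\partial_t\gamma}{2\gamma^2}.$$

Both $\beta$ and $Q$ belong to $\mathcal G^0$. We extend them to $D_0$ by $\beta=1$ and $Q=0$.

### 2.3. The local Dirichlet-to-Neumann map

Let $F\in C^\infty([0,T];L^2)$ vanish near $t=0$. On $\Omega$ or $\widetilde\Omega$, the problem $-\Delta v+Vv=F$, $v(0)=0$, has a unique solution $v\in C^\infty([0,T];H^2\cap H_0^1)$, and

$$\|v\|_{H^m(0,T;L^2)}\le C_m\|F\|_{H^m(0,T;L^2)}\qquad(m\ge0).\tag{2.2}$$

This follows from Galerkin's method: multiply by $\bar c\,\bar v$, take real parts, and repeat for the time derivatives. Hence, for $f\in C_c^\infty(\Sigma\times(0,T))$, equation (1.1) has a unique solution with boundary value $f$ and $u(0)=0$. We set

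$$\Lambda^\Sigma f=\gamma\,\partial_\nu u|_{\Sigma\times(0,T)}.$$

### 2.4. The misfit functional

Given two admissible triples, let $G_j:F\mapsto v$, $j=1,2$, be the solution operators on $\widetilde\Omega$. Fix nonempty open sets $D_y,D_z\subset D_0$ and define

$$\mathcal J=\|\mathbf 1_{D_y}(G_1-G_2)\mathbf 1_{D_z}\|_{\mathcal L(L^2(\widetilde\Omega\times(0,T)))}.$$

This is a time-dependent counterpart of the functional in [12]. Indeed, let $v_1={}^tG_1F_1$ and $v_2=G_2F_2$ have smooth sources in $D_y$ and $D_z$. Green's formula in $D_0$ gives

$$\langle(G_2-G_1)F_2,F_1\rangle=\int_0^T\!\!\int_\Sigma(v_2\,\partial_\nu v_1-v_1\,\partial_\nu v_2)\,dS\,dt.$$

### 2.5. The uniqueness theorem

**Theorem 2.1.** *Let $(\gamma_j,\rho_j,q_j)$, $j=1,2$, be admissible. Then $\Lambda_1^\Sigma=\Lambda_2^\Sigma$ if and only if*

$$\gamma_1=\gamma_2,\quad\partial_\nu\gamma_1=\partial_\nu\gamma_2\quad\text{on }\Sigma\times(0,T),\tag{2.3}$$

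$$\beta_1=\beta_2,\quad Q_1=Q_2\quad\text{a.e. in }\Omega\times(0,T).\tag{2.4}$$

*Moreover, (2.4) already follows from $\mathcal J=0$.*

**Corollary 2.2.** *Suppose that $\Lambda_1^\Sigma=\Lambda_2^\Sigma$.*

*(a) If $q_1=q_2=0$, then $\gamma_1=\gamma_2$ and $\rho_1=\rho_2$ in $\Omega\times(0,T)$.*

*(b) If $\gamma_1=\gamma_2$, then $\rho_1=\rho_2$ and $q_1=q_2$ in $\Omega\times(0,T)$.*

## 3. Proof of the main result

### 3.1. Technical tools

#### 3.1.1. A scale of spaces in time

Fix an open interval $I\Subset(0,T)$. After multiplication by a Gevrey cutoff equal to one on $I$, the Fourier transforms in time of $\beta_j$ and $Q_j$ are bounded by $C\exp(-2a_0|\sigma|^{2/3})$, uniformly in $x$, for some $a_0>0$.

Consider the functions $g(t,s)$ of Gevrey order $5/4$ with compact support in $I\times I$. For $0<a<1$, let $\mathcal H_a$ be the dual of their completion in the norm

$$\big\|\exp\big(aa_0(|\sigma|^{2/3}+|\sigma'|^{2/3})\big)\,\hat g(\sigma,\sigma')\big\|_{L^2}.$$

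We call $a$ the *level*. These Hilbert spaces increase with $a$, and the inclusions are injective with norm at most one. They contain $H^{-m}(I\times I)$ for every $m$. In particular they contain $\mathbf e=\delta(t-s)$.

By Young's inequality, multiplication by the coefficients is bounded on each $\mathcal H_a$, uniformly in $a$. Also $|\sigma|e^{-\alpha|\sigma|^{2/3}}\le C\alpha^{-3/2}$. Let $V^{(j)}$ be the operator in (2.1) for the $j$th triple, acting in $t$, and let ${}^tV^{(j)}$ be its transpose, acting in $s$. Each of these satisfies

$$\|V(x)\|_{\mathcal H_a\to\mathcal H_{a+\alpha}}\le B\alpha^{-3/2}\qquad(0<a<a+\alpha<1).\tag{3.1}$$

A measurable family satisfying (3.1) will be called a *potential of size $B$*. For two commuting potentials, put

$$L_1=\Delta_x-V_1(x),\qquad L_2=\Delta_y-V_2(y).$$

A *product solution at level $a$* is a continuous $\mathcal H_a$-valued function $K(x,y)$ with $L_1K=L_2K=0$. In the application, $V_1=V^{(1)}$ and $V_2={}^tV^{(2)}$.

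We use the following *interior estimates*. If $\Delta u=Vu$ in a ball of radius $r\le1$, then the $C^1$ and $H^2$ norms of $u$ on the half ball, at level $a+\alpha$, are at most

$$C(r\alpha)^{-C}\|u\|_{L^1(\mathcal H_a)}.$$

This follows from finitely many applications of the estimates for the Newtonian potential. It applies to product solutions jointly in $(x,y)$, and also to each variable in turn, which bounds their $H^2_x\otimes H^2_y$ norms.

#### 3.1.2. Green kernels and unique continuation

**Proposition 3.1.** *The Schwartz kernel of $G_j$, restricted to $t,s\in I$, is an $\mathcal H_a$-valued function on $\widetilde\Omega\times\widetilde\Omega$ for every $a$. It satisfies $\|G_j(x,y)\|_a\le C_a|x-y|^{2-n}$ and*

$$(\Delta_x-V^{(j)})G_j=(\Delta_y-{}^tV^{(j)})G_j=-\delta(x-y)\,\mathbf e.$$

**Proposition 3.2.** *Let $V$ be a potential on a connected open set. If $u\in L^1_{\rm loc}(\mathcal H_a)$ solves $\Delta u=Vu$ and vanishes on a nonempty open subset, then $u=0$.*

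#### 3.1.3. Continuation towards the diagonal

For $\varepsilon>0$, set $A=\{\varepsilon/2<|x|<4\}$ and

$$\mathcal X=\{(x,y)\in A\times A:\ x\ne y,\ \max(|x|,|y|)>1\}.$$

**Proposition 3.3.** *There are $\varepsilon,B_*\in(0,1)$, depending only on $n$, with the following property. Let $V_1,V_2$ be commuting potentials of size $B_*$ on $A$. Let $K$ be a product solution on $\mathcal X$ at level $1/10$, with $\|K\|\le C|x-y|^{2-n}$. Then there is a product solution at level $2/5$ on*

$$\{3/5<|y|<2,\ 0<|x-y|<1/8\}$$

*that equals $K$ for $|y|>1$. Denoting it again by $K$, we have*

$$\|K(x,y)\|_{2/5}\le\exp\big(C|\log|x-y||^{22}\big).\tag{3.2}$$

**Proposition 3.4.** *For all small $r$, this solution satisfies*

$$\int_{4/5<|y|<3/2}\int_{|x-y|<r}\|K(x,y)\|_{3/5}\,dx\,dy\le Cr^{5/4}.\tag{3.3}$$

### 3.2. Proof of Theorem 2.1 and Corollary 2.2

Let $\Lambda_j'$ be the Dirichlet-to-Neumann map of (2.1) in $\Omega$. Then

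$$\Lambda_j^\Sigma f=\gamma_j^{1/2}\Lambda_j'(\gamma_j^{1/2}f)-\tfrac12(\partial_\nu\gamma_j)f.\tag{3.4}$$

Thus (2.3) and (2.4) imply $\Lambda_1^\Sigma=\Lambda_2^\Sigma$. We prove the converse in two steps.

#### 3.2.1. The boundary step

Let $H$ denote harmonic extension to $\Omega$, and let $\Lambda_0$ be the Dirichlet-to-Neumann map of the Laplacian. If $v$ solves (2.1) with boundary value $f$, then

$$\langle\Lambda_j'f,g\rangle=\langle\Lambda_0f,g\rangle+\int_0^T\!\!\int_\Omega(V^{(j)}v)\,Hg.\tag{3.5}$$

By (2.2), the last term is bounded by $C\|Hf\|_{H^2(0,T;L^2)}\|Hg\|_{L^2}$.

Take $f_\lambda=f_0e^{i\lambda\xi\cdot x}$. Here $f_0\in C_c^\infty(\Sigma\times(0,T))$ is real, and the tangential part $\xi_{\tan}$ of $\xi$ does not vanish on its support. Since $H:L^2(\partial\Omega)\to L^2(\Omega)$ is compact, (3.4) and (3.5) give, as $\lambda\to\infty$,

$$\langle\Lambda_j^\Sigma f_\lambda,\bar f_\lambda\rangle=\langle\Lambda_0(\gamma_j^{1/2}f_\lambda),\gamma_j^{1/2}\bar f_\lambda\rangle-\tfrac12\iint(\partial_\nu\gamma_j)f_0^2+o(1).$$

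The principal symbol of $\Lambda_0$ is the length of the covector. So the first term on the right is $\lambda\iint\gamma_jf_0^2|\xi_{\tan}|+o(\lambda)$. Hence $\gamma_1=\gamma_2$ on $\Sigma\times(0,T)$. The first terms then coincide exactly, and (2.3) follows.

By (3.4), density and causality, $\Lambda_1'f=\Lambda_2'f$ on $\Sigma$ for all $f\in C^\infty([0,T];H^{1/2})$ that vanish near $t=0$ and are supported in a compact subset of $\Sigma$.

Let $F\in C_c^\infty(D_0\times(0,T))$. The trace of $G_1F$ on $\partial\Omega$ is such an $f$. Inside $\Omega$, replace $G_1F$ by the solution of the second equation with this trace. The Cauchy data match on $\Sigma$, so the resulting function is $G_2F$. Thus $G_1F=G_2F$ in $D_0$, and $\mathcal J=0$.

#### 3.2.2. The interior step

Assume $\mathcal J=0$, and fix $I\Subset(0,T)$. Call a ball $W\subset\widetilde\Omega$ *good* if $V^{(1)}=V^{(2)}$ on $W\times I$ and the two kernels agree on $W\times W$.

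On any connected open set where the potentials agree, $G_1-G_2$ is a product solution, because the point masses cancel. Applying Proposition 3.2 in each variable shows that every ball in $D_0$ is good.

We claim that if $W=B(p,d)$ is good, then so is $B(p,5d/4)$, provided that $d$ is small. The smallness will depend only on $n$, the constant $B$ in (3.1) and $\operatorname{dist}(p,\partial\widetilde\Omega)$. Chains of balls then give (2.4) on $I$, and $I$ is arbitrary.

To prove the claim, define

$$K(x,y)=G_1(x,y)\ \text{ if }y\in W,\qquad K(x,y)=G_2(x,y)\ \text{ if }x\in W.$$

The two definitions are compatible, and $K$ is a product solution off the diagonal. Apply the inversion $x\mapsto p+dx/|x|^2$ in both variables and multiply by $d^{n-2}|x|^{2-n}|y|^{2-n}$. This Kelvin transform preserves the fundamental solution and multiplies the potentials by $d^2|x|^{-4}$. For small $d$, Propositions 3.3 and 3.4 apply.

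Work near the diagonal over the annulus $4/5<|y|<3/2$. By (3.3), along a sequence $r\to0$,

$$r^{-1}\int_{|x-y|<r}\|K\|_{3/5}\,dx\to0\quad\text{for a.e. }y.$$

A test function that vanishes at $y$, cut off at scale $r$ about $y$, has Laplacian $O(1/r)$. Hence $L_1K(\cdot,y)$ annihilates it. The same holds with the variables exchanged, so

$$L_1K=-b(y)\delta(x-y),\qquad L_2K=-b'(x)\delta(x-y).$$

Testing against a fixed cutoff shows that $b$ and $b'$ are locally integrable. For $|y|>1$ we have $b(y)=\mathbf e$.

Compute $L_1L_2K$ in both orders against $\phi(x)\psi(y)$, where $\phi,\psi$ are supported in one small ball. This gives

$$\int b\,\phi\,\Delta\psi-\int b'\,\psi\,\Delta\phi=\int(V_2b-V_1b')\,\phi\psi.$$

Replace $(\phi,\psi)$ by $(e^{i\xi\cdot x}\phi,e^{-i\xi\cdot x}\psi)$ and compare powers of $\xi$. The quadratic terms give $b=b'$. The linear terms give $\nabla b=0$, so $b=\mathbf e$ throughout the annulus. The constant terms give $V_1\mathbf e=V_2\mathbf e$.

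The last two distributions are the Schwartz kernels of the transformed operators $V^{(1)}$ and $V^{(2)}$. Thus $\beta_1=\beta_2$ and $Q_1=Q_2$ on $B(p,5d/4)\times I$. The kernels agree on this ball by Proposition 3.2. This proves the claim and the theorem. ∎

*Proof of Corollary 2.2.* Part (b) is immediate from (2.4). In case (a), $u=1$ solves both equations. So $\gamma_1^{1/2}-\gamma_2^{1/2}$ solves their common reduced equation (2.1). Its Cauchy data on $\Sigma$ vanish by (2.3), and its extension by zero to $D_0$ is still a solution. Multiply it by a fixed nonzero function of $s$ and apply Proposition 3.2. This gives $\gamma_1=\gamma_2$, and then $\rho_1=\rho_2$. ∎

## 4. Proof of the technical propositions

### 4.1. Green kernels

*Proof of Proposition 3.1.* Omit the index $j$. Let $N$ be the Dirichlet inverse of $-\Delta$ in $\widetilde\Omega$. On $C_c^\infty((0,T);L^2)$ we have $G=N-NVG=N-GVN$. Iteration gives

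$$G=\sum_{i<2n}(-NV)^iN+(NV)^nG(VN)^n.$$

Since $0\le N(x,y)\le C|x-y|^{2-n}$, each term of the sum has a kernel bounded by $C|x-y|^{2-n}$ in a negative Sobolev space on $I\times I$.

The kernel of $N^n$ is bounded. So the spatial kernels of $(NV)^n$ and $(VN)^n$ are differential operators in time, of order at most $n$, with bounded coefficients. By (2.2), the kernel of the last term at $(x,y)$ is a uniformly bounded bilinear form on $H^n_0(I)\times H^n_0(I)$. It is therefore bounded in a negative Sobolev space too. The two equations for $G$ follow from the first two identities. ∎

### 4.2. Unique continuation and a Hartogs lemma

Let $D$ be bounded and open. A function $\varphi$, continuous near $\overline D$, is a *weight on $D$ with constants $\kappa$ and $\tau_0\ge1$* if

$$\|e^{\tau\varphi}u\|_{L^2}\le\kappa\tau^{-3/2}\|e^{\tau\varphi}\Delta u\|_{L^2}\qquad(u\in H^2_0(D),\ \tau\ge\tau_0).$$

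We recall Hörmander's estimate [13, Chapter VIII]. Let $\varphi$ be smooth near a compact set. Suppose that, on this set, $\nabla\varphi\neq0$ and the Hessian of $\varphi$ has positive trace on every two-dimensional plane containing $\nabla\varphi$. Then, for large $\tau$ and $u$ supported in the set,

$$\tau^{3/2}\|e^{\tau\varphi}u\|+\tau^{1/2}\|e^{\tau\varphi}\nabla u\|\le C\|e^{\tau\varphi}\Delta u\|.\tag{4.1}$$

The exponent $3/2$ in our hypothesis on the coefficients comes from this estimate.

**Lemma 4.1.** *Let $\varphi$ be a weight on $D$, and let $L=\Delta-V$ with $V$ of size $B$. Suppose that $\mu\ge1$ and*

$$\kappa B(2\mu/\alpha)^{3/2}\le e^{-1}.\tag{4.2}$$

*Put $\Gamma=1+\kappa+B\alpha^{-3/2}$. For $\tau\ge\tau_0$ there are operators $R,E$, with range in $H_0^2(D)$, such that $RL=1-E$ on $H_0^2(D)$. In $L^2(D,e^{2\tau\varphi})$, from level $a$ to level $a+2\alpha$,*

$$\|R\|+\|LR\|\le C\Gamma,\qquad\|E\|+\|LE\|\le C\Gamma e^{-\mu\tau}.$$

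*Proof.* Let $P$ be the orthogonal projection onto $\Delta H_0^2(D)$ in the weighted scalar space. Put $R_0=\Delta^{-1}P$, so that $\|R_0\|\le\kappa\tau^{-3/2}$. With $k=\lceil\mu\tau\rceil$, set

$$R=\sum_{i<k}(R_0V)^iR_0,\qquad E=(R_0V)^k.$$

The sum telescopes to give $RL=1-E$. By (3.1) and (4.2), both $R_0V$ and $VR_0$ have norm at most $e^{-1}$ when the level rises by $\alpha/k$. The bounds now follow from

$$LR=(P-VR_0)\sum_{i<k}(VR_0)^i,\qquad LE=(P-VR_0)V(R_0V)^{k-1}.\quad∎$$

*Proof of Proposition 3.2.* It suffices to show that, for small $d$, vanishing on $B(p,d)$ implies vanishing on $B(p,2d)$.

For a large fixed $\lambda$, (4.1) and scaling show that $\varphi=\exp(-\lambda|x-p|^2/d^2)$ is a weight on $\{d/2<|x-p|<3d\}$ with $\kappa=Cd^2$. So (4.2) holds with $\mu=1$, a fixed small $\alpha$, and small $d$.

Let $\chi\in C_c^\infty(B(p,3d))$ equal one on $B(p,2d)$. From $\chi u=RL(\chi u)+E(\chi u)$ we obtain, at a higher level,

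$$\|e^{\tau\varphi}\chi u\|\le C\exp(\tau e^{-4\lambda}).$$

Letting $\tau\to\infty$ gives $u=0$ on $B(p,2d)$ at that level. The inclusions are injective, so the same holds at level $a$. ∎

**Lemma 4.2.** *Let $\varphi_j$ be weights on $D_j$ with the same constants, and let $V_j$ be commuting potentials of size $B$ near $\overline D_j$. Put $\Phi=\varphi_1(x)+\varphi_2(y)$. Let $f_1,f_2$ have compact support in $D_1\times D_2$, and put $g=L_2f_1-L_1f_2$.*

*Assume that $f_1,f_2,\Delta_yf_1,\Delta_xf_2$ and $g$ are square integrable at level $a$, and that $g$ is supported in $\{\Phi\le0\}$. Assume also (4.2), with $\mu=\max(1,\sup_{\operatorname{supp}f}\Phi)$.*

*Then there is $v$ on $\{\Phi>0\}$, vanishing outside $\overline D_1\times\overline D_2$, with $L_jv=f_j$. For $0<\eta\le1$,*

$$\|v\|_{L^2(\{\Phi>\eta\};\mathcal H_{a+6\alpha})}\le C\Gamma^3(\|f\|+\|g\|)\Big(e^{\mu\tau_0}+\frac{1+\sup_{D_1\times D_2}|\Phi|}{\eta}\Big).$$

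*Proof.* Let $R_j,E_j$ be given by Lemma 4.1. Operators with different indices commute. Put $v_\tau=R_1f_1$, extended by zero, and $h=f_1-L_1v_\tau$. Then

$$L_2v_\tau-f_2=R_1g-E_1f_2,\qquad L_2h=(1-L_1R_1)g+L_1E_1f_2.$$

Also $h=R_2L_2h+E_2h$. We have $\|e^{\tau\Phi}g\|\le\|g\|$ and $\|e^{\tau\Phi}f\|\le e^{\mu\tau}\|f\|$. Hence, at level $a+4\alpha$,

$$\|e^{\tau\Phi}(L_jv_\tau-f_j)\|\le C\Gamma^2(\|f\|+\|g\|),\qquad j=1,2.\tag{4.3}$$

Let $\tau_i=\tau_0+i/(1+\sup|\Phi|)$ and $w_i=v_{\tau_{i+1}}-v_{\tau_i}$. Consecutive weights $e^{\tau_i\Phi}$ differ by a factor of at most $e$. Write $w_i=R_1L_1w_i+E_1w_i$ with parameter $\tau_i$. Using (4.3) for the first term and the smallness of $E_1$ for the second gives

$$\|e^{\tau_i\Phi}w_i\|\le C\Gamma^3(\|f\|+\|g\|)$$

at level $a+6\alpha$. So $v=v_{\tau_0}+\sum w_i$ converges on each set $\{\Phi>\eta\}$, with the stated bound. The equations follow from (4.3). ∎

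We shall apply this lemma with $f_j=\Theta L_j(\chi K)$. Here $K$ is a product solution, $\chi$ vanishes near the set where $K$ is undefined, and $\Theta$ is a further cutoff. In this case

$$g=[\Delta_y,\Theta]L_1(\chi K)-[\Delta_x,\Theta]L_2(\chi K)$$

is supported in $\operatorname{supp}\nabla\Theta\cap\operatorname{supp}\nabla\chi$. The interior estimates give the required regularity. The function $\chi K-v$ is then a product solution in the interior of $\{\Theta=1,\ \Phi>0\}$.

### 4.3. Continuation towards the diagonal

We first reach a tube of small fixed radius.

**Lemma 4.3.** *Given $r_*\in(0,1/8)$, there are $\varepsilon,B_*\in(0,1)$, depending only on $n$ and $r_*$, with the following property. For $K$ as in Proposition 3.3, there is a bounded product solution at level $3/10$ on*

$$\{1/2<|y|<2,\ r_*<|x-y|<1/8\}$$

*that equals $K$ for $|y|>1$.*

*Proof.* Put $\lambda=r_*/100$, and choose $\varepsilon$ with $\lambda\log(2\varepsilon)<-6$. Let $D_1=D_2=\{\varepsilon<|x|<3\}$ and

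$$\psi(x)=\log|x|+|x|^2-11.$$

On $D_1$ we have $\psi<-0.9$, and the Hessian of $\psi$ has trace at least $4$ on every plane. For unit vectors $\omega,\tilde\omega$ with $|\omega-\tilde\omega|=\lambda/10$, set

$$\varphi_1(x)=\max(\omega\cdot x,\tilde\omega\cdot x)+\lambda\psi(x),\qquad\varphi_2(y)=\varphi_1(-y).$$

To see that these are weights, we use the two-weight device of [2]. The function $\omega\cdot x+\lambda\psi$ has exactly one critical point in $\overline D_1$, at an interior point $-\varrho\omega$. There $\tilde\omega\cdot x>\omega\cdot x$. The same holds with $\omega$ and $\tilde\omega$ exchanged. Apply (4.1) to each of the two smooth functions, cutting $u$ off near its critical point. Each cutoff error lies where the other function is strictly larger. Adding the estimates therefore absorbs both errors for large $\tau$.

Take $\chi=0$ near the complement of $\mathcal X$, and $\chi=1$ outside

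$$\{|x|,|y|\le1+\lambda/2\}\cup\{|x-y|\le\lambda/2\}.$$

Take $\Theta\in C_c^\infty(D_1\times D_2)$ equal to one for $2\varepsilon\le|x|,|y|\le5/2$. On the support of $g$ there are two cases.

- If $\min(|x|,|y|)\le2\varepsilon$, then $\Phi\le6+\lambda\log(2\varepsilon)<0$.
- Otherwise $\max(|x|,|y|)\ge5/2$. Then $|x-y|\le\lambda/2$, and $\Phi\le(0.5+0.6-1.8)\lambda<0$.

Fix $\alpha=1/100$ and choose $B_*$ so that (4.2) holds. On the set

$$O_\omega=\{1/4<|x|,|y|<5/2,\ \omega\cdot(x-y)>r_*/2\}$$

we have $\Phi>50\lambda-26\lambda>0$. Lemma 4.2 gives a product solution $K_\omega=\chi K-v$ on $O_\omega$ at level $3/10$.

It remains to glue these solutions. Fix $y$. From a point of $O_\omega$ with $|x|>1+\lambda/2$, move $x$ orthogonally to $\omega$ with $|x|$ increasing. Along this ray $\Phi>0$ and $f_1=0$, and $v=0$ once $|x|>3$. By Proposition 3.2, $K_\omega=K$ at the starting point.

Since $n\ge3$, any point of $O_\omega\cap O_{\omega'}$ can be moved into $\{|x|>1+\lambda/2\}$ in the same way, orthogonally to both $\omega$ and $\omega'$. Hence the $K_\omega$ agree with each other. They also agree with $K$ for $|y|>1$. Finitely many $O_\omega$ cover the closure of the required set. ∎

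To shrink the tube we need weights with explicit constants.

**Lemma 4.4.** *Let $J$ be large, depending on $n$, and let $0<r_0\le J^{-20}$. Let $P$ be a real quadratic form whose Hessian has norm at most $10J^2$ and trace at least $2$ on every plane. For $|\omega|=1$, the function $\varphi=\omega\cdot x/r_0+P/2$ is a weight on $B(0,4J^{-4})$, with $\kappa=Cr_0$ and $\tau_0=1$.*

*Proof.* Put $w=e^{\tau\varphi}u$, $p=\tau\nabla\varphi$, $\mathsf H=\tau\varphi''$ and $h=\mathsf H(\omega,\omega)$. Then $|p-\tau\omega/r_0|\le\tau$. Write

$$e^{\tau\varphi}\Delta u=\mathsf Sw+\mathsf Aw,\qquad\mathsf S=\Delta+|p|^2,\quad\mathsf A=-2p\cdot\nabla-\operatorname{tr}\mathsf H.$$

Integration by parts gives

$$\|e^{\tau\varphi}\Delta u\|^2=\|\mathsf Sw\|^2+\|\mathsf Aw\|^2+4\int\big(\mathsf H(\nabla w,\nabla\bar w)+\mathsf H(p,p)|w|^2\big).$$

The hypotheses on $P$ imply

$$\mathsf H(\xi,\bar\xi)\ge(\tau/2-h)|\xi|^2-C\tau J^4|\omega\cdot\xi|^2,\qquad\mathsf H(p,p)\ge(h-C\tau J^2r_0)|p|^2.$$

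Since $(\mathsf Sw,w)=\|pw\|^2-\|\nabla w\|^2$, the integral is at least

$$\frac\tau4\big(\|\nabla w\|^2+\|pw\|^2\big)-C\tau J^2|(\mathsf Sw,w)|-C\tau J^4\|\partial_\omega w\|^2-C\tau J^2r_0\|pw\|^2.$$

The definition of $\mathsf A$ gives

$$\|\partial_\omega w\|\le Cr_0\big(\tau^{-1}\|\mathsf Aw\|+\|\nabla w\|+J^2\|w\|\big).$$

As $|p|\ge\tau/(2r_0)$ and $r_0\le J^{-20}$, all negative terms are absorbed by $\|\mathsf Sw\|^2$, $\|\mathsf Aw\|^2$ and half of the first term. What remains is at least $C^{-1}\tau^3r_0^{-2}\|w\|^2$. ∎

**Lemma 4.5.** *Let $J\ge J_0(n)$, $1\le\theta\le J$ and $|y_0|\le1$. Let $r(y)$ be a positive multiple of $e^{-\theta|y|^2}$, with $r_0=r(y_0)\le J^{-20}$. Let the potentials have size at most one. Suppose that $K$ is a product solution at level $a\le2/5$, bounded by $M$, on*

$$\{|y-y_0|<1/J,\ r(y)<|x-y|<1/8\}.$$

*Then, for $y$ near $y_0$, it extends at level $a+J^{-11}$ to $|x-y|>(1-J^{-9})r(y)$. For $y=y_0$ the extension is bounded by $r_0^{-C}M$.*

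*Proof.* Put $\delta=J^{-4}$, $\eta=J^{-9}$ and $b=\theta y_0$. Translate $y_0$ to the origin, so that $r(y)=r_0\exp(-2b\cdot y-\theta|y|^2)$. We remove the linear term by the Möbius map

$$\tilde x=\frac{x-|x|^2b}{\sigma(x)},\qquad\sigma(x)=1-2b\cdot x+|b|^2|x|^2.$$

It satisfies $|\tilde x-\tilde y|^2=|x-y|^2/(\sigma(x)\sigma(y))$. The associated Kelvin transform multiplies solutions by $\sigma^{(n-2)/2}$ in each variable, and multiplies potentials by $\sigma^2$. Taylor's formula gives

$$\frac{r(y)}{r_0\sigma(y)}=1-P(\tilde y)-\tfrac12|\tilde y|^2+O(J^3|\tilde y|^3),$$

where

$$P(y)=(\theta+|b|^2-\tfrac12)|y|^2-2(b\cdot y)^2.$$

This form $P$ satisfies the hypotheses of Lemma 4.4. On the tube, $\sigma(x)/\sigma(y)=1+O(Jr_0)$. Dropping the tildes, we conclude that $K$ is defined for $|x|,|y|<5\delta$ whenever

$$|x-y|>r_0Z(y),\qquad Z(y)=1-P(y)-\tfrac14|y|^2+\eta.$$

Let $\chi$ pass from $0$ to $1$ as $|x-y|/r_0-Z(y)$ passes from $\eta/2$ to $\eta$. Let $\Theta(y)$ equal one for $|y|\le\delta$ and be supported in $|y|<2\delta$. On $D_1=D_2=B(0,4\delta)$, use the weights

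$$\varphi_1=\frac{\omega\cdot x}{r_0}+\frac{P(x)}2,\qquad\varphi_2=-\frac{\omega\cdot y}{r_0}+\frac{P(y)}2-1+10\eta.$$

On $\operatorname{supp}f$ we have $\Phi\le13\eta-|y|^2/4$. Thus $\mu=1$. On $\operatorname{supp}g$ we have $|y|\ge\delta$, so $\Phi<0$. Condition (4.2) holds with $\alpha=J^{-11}/10$, because $r_0\alpha^{-3/2}\le CJ^{-7/2}$.

On the set

$$U_\omega=\{|y|<r_0,\ |x-y|<2r_0,\ \omega\cdot(x-y)>(1-6\eta)r_0\}$$

we have $\Phi\ge3\eta$. Lemma 4.2 gives a product solution $K_\omega=\chi K-v$ there. All cutoff scales, as well as $\alpha$, $\eta$ and $1/\sup|\Phi|$, are at least a fixed power of $r_0$. The interior estimates therefore bound $K_\omega$ by $r_0^{-C}M$ at distance $\eta r_0/2$ or more from $\partial U_\omega$.

Take a point of $U_\omega$ with $|x-y|>(1+3\eta)r_0$. Along the ray from $x$ in the direction $\omega$, we have $f_1=0$ and $\Phi>0$, and the ray leaves $D_1$. Hence $v=0$ and $K_\omega=K$ at that point.

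Moving $x$ radially away from $y$, up to distance $2r_0$, preserves each $U_\omega$ and the original domain. So Proposition 3.2 shows that the $K_\omega$ agree with each other and with $K$. Returning to the original coordinates changes distances on the tube by a relative amount $O(Jr_0)\ll\eta$. This proves the lemma. ∎

*Proof of Proposition 3.3.* Suppose that $K$ has been continued at level $a$, with bound $M\ge1$, to

$$\{\varrho<|y|<2,\ J^{-21}<|x-y|<1/8\},\qquad1/2\le\varrho\le3/5.$$

Put $\varrho'=\varrho+1/J$ and

$$r_\theta(y)=e^4J^{-21}\exp\big(-\theta(|y|^2-\varrho'^2)\big).$$

Since $r_1\ge J^{-21}$, the solution is defined for $|x-y|>r_1(y)$. We increase $\theta$ from $1$ to $J$ in steps of size $J^{-9}$.

- For $|y|\le\varrho'$ the radius does not decrease, so no extension is needed.
- For $|y|>1$ the original $K$ is defined up to the diagonal. Its norm outside the tube is at most $e^{CJ}$.
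- For $\varrho'<|y|\le1$ we have $r_\theta\le J^{-20}$, and the radius decreases by a factor no smaller than $1-J^{-9}$. Lemma 4.5 applies.

For fixed $y$ the extension is unique by Proposition 3.2, so the local extensions fit together. Each step multiplies the bound by at most $e^{CJ}$, and there are at most $J^{10}$ steps.

For $|y|>\varrho+2J^{-1/2}$ we have $r_J(y)\le e^{-\sqrt J}\le(2J)^{-21}$. Thus $K$ extends to $|x-y|>e^{-\sqrt J}$ there, and our supposition is reproduced with

$$(J,\varrho,a,M)\longmapsto\big(2J,\ \varrho+2J^{-1/2},\ a+J^{-1},\ Me^{CJ^{11}}\big).$$

Choose $J_0=J_0(n)$ so large that the total increases of $\varrho$ and $a$ are each less than $1/10$. Start the iteration from Lemma 4.3 with $r_*=J_0^{-21}$. For $J=2^iJ_0$ we obtain the bound $\exp(CJ^{11})$ where $|x-y|>e^{-\sqrt J}$. This is (3.2). ∎

### 4.4. The order of the singularity

For a large integer $j$ and $\epsilon>0$, set

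$$L=j^{23},\qquad\psi(y)=|y|^2-\tfrac49,\qquad r(y)=\epsilon e^{-j\psi(y)}.$$

With $z=x-y$, define

$$w=|z|^{n-3/2}\min\{1,|z|/r(y)\}^L,\qquad[v]^2=\iint w^2\|v\|^2\,|z|^{-n}\,dz\,dy.$$

**Lemma 4.6.** *There is $C_*=C_*(n)$ such that, for large $j$ and $\epsilon\le j^{-C_*}$,*

$$[v]\le j^{C_*}\big([\,|z|\Delta_xv]+[\,|z|\Delta_yv]\big)$$

*for all Hilbert-valued $v\in H^2$ with compact support in $\{\psi(y)>0,\ |y|<2,\ 0<|z|<1\}$.*

*Proof.* We may assume that $v$ is scalar and smooth. Put $X=[v]$, and let $F$ be the sum in parentheses. The symbol $\lesssim$ will hide a factor $j^C$, with $C$ depending only on $n$.

Let $D=(\Delta_y-\Delta_x)v$. From now on use $(y,z)$ as coordinates, so that

$$\Delta_yv-2\nabla_y\cdot\nabla_zv=D,\qquad[\,|z|D]+[\,|z|\Delta_zv]\le2F.\tag{4.4}$$

*Step 1: reduction to finitely many moments.* Fix $y$ and put $g=|z|^2\Delta_zv$. Let $v_l(\varrho)$ and $g_l(\varrho)$ be the components of spherical harmonic degree $l$ on $|z|=\varrho$. Set

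$$M_l(\varrho)=\int_0^\varrho s^{l+n-2}g_l(s)\,\frac{ds}s.$$

Since $v$ has compact support, $M_l(\infty)=0$ and

$$-(2l+n-2)v_l(\varrho)=\varrho^{2-n-l}M_l(\varrho)+\varrho^l\int_\varrho^\infty s^{-l}g_l(s)\,\frac{ds}s.$$

By Young's inequality in $\log\varrho$, the last term times $w$ is bounded in $L^2(d\varrho/\varrho)$ by $C\|wg_l\|$.

The function $w\varrho^{2-n-l}$ has logarithmic slope $L+\frac12-l$ for $\varrho<r(y)$, and $\frac12-l$ for $\varrho>r(y)$. Its value at $r(y)$ is

$$\nu_l(y)=r(y)^{1/2-l}.$$

Write $M_l$ as an integral from $\infty$ if $l=0$, and from $0$ if $l>L$. If $1\le l\le L$, write it as $M_l(r(y))$ plus an integral from $r(y)$. In every case the resulting integral kernel is at most $\exp(-\frac12|\log(\varrho/s)|)$. Therefore

$$X\le CF+C\sum_{l=1}^L\|\nu_lM_l(r(y))\|_{L^2(dy\,d\omega)}.\tag{4.5}$$

For $l=0$ and $l=L+1$, the Cauchy–Schwarz inequality also gives, for each $y$,

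$$\nu_l\|M_l(r(y))\|\le C\|wg_l\|.\tag{4.6}$$

*Step 2: null vectors.* Let $\mathcal N$ be the set of $\zeta\in\mathbb C^n$ whose real and imaginary parts are orthonormal, with its invariant probability measure. The polynomial $p_l=(\zeta\cdot z)^l$ is harmonic. For a spherical harmonic $M$ of degree $l\le L+1$, put

$$b(\zeta)=\int_{S^{n-1}}p_lM.$$

Let $d_l$ be the dimension of the space of such harmonics. Schur orthogonality gives

$$\|b\|_{L^2(\mathcal N)}^2=d_l^{-1}\|p_l\|_{L^2(S^{n-1})}^2\|M\|^2.$$

Hence $\|M\|\lesssim\|b\|\lesssim\|M\|$ and $\sup|b|^2\le d_l\|b\|^2$. For real $\xi\neq0$, the set $\{|\zeta\cdot\xi|<\eta|\xi|\}$ has measure at most $C\eta$. Taking $\eta=1/(2Cd_l)$, we obtain

$$|\xi|\,\|b\|_{L^2(\mathcal N)}\lesssim\|(\zeta\cdot\xi)b\|_{L^2(\mathcal N)}.\tag{4.7}$$

The function $b$ associated with $M_l(r(y))$ is

$$b_l(y,\zeta)=\int_{|z|<r(y)}p_l\,\Delta_zv\,dz.$$

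Norms below are taken in $L^2(dy\,d\zeta)$.

*Step 3: a recursion on small cubes.* Partition $y$-space into cubes $U$ of side $1/(jL)$. We need only those for which $3U$ meets the projection of $\operatorname{supp}v$. Let $X_U$ and $F_U$ be the parts of $X$ and $F$ over $3U$, and let $r_0$ be the value of $r$ at the centre.

On $3U$ we have $r/r_0=1+O(1/L)$ and $r_0\le2\epsilon$. So $\nu_l$ is comparable to $r_0^{1/2-l}$ for $l\le L+1$. Also, $w$ is comparable to $r_0^{n-3/2}$ where $|z|/r_0=1+O(1/L)$.

Let $\theta(z)$ pass from $1$ to $0$ as $|z|/r_0$ passes from $1$ to $1+1/L$. Define

$$c_l=r_0^{1/2-l}\int\theta p_l\,\Delta_zv\,dz=r_0^{1/2-l}\int v\,\Delta(\theta p_l)\,dz.$$

The last integrand is supported in the thin shell. On $3U$, for $0\le l\le L+1$, it follows that

$$\|c_l\|\lesssim X_U,\qquad\|c_l-r_0^{1/2-l}b_l\|\lesssim F_U,\qquad\|c_0\|+\|c_{L+1}\|\lesssim F_U.\tag{4.8}$$

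The third bound uses (4.6).

Multiply the equation in (4.4) by $r_0^{1/2-l}\Delta(\theta p_{l+1})$ and integrate in $z$. Since $\nabla p_{l+1}=(l+1)\zeta p_l$, we get, for $0\le l\le L$,

$$r_0\Delta_yc_{l+1}+2(l+1)\,\zeta\cdot\nabla_yc_l=f_l+\operatorname{div}_yf_l',\tag{4.9}$$

where

$$f_l=r_0^{1/2-l}\int D\,\Delta(\theta p_{l+1})\,dz,\qquad f_l'=-2r_0^{1/2-l}\int p_{l+1}\nabla\theta\,\Delta_zv\,dz.$$

Both $f_l$ and $f_l'$ have norm $\lesssim F_U$.

Let $\chi\in C_c^\infty(3U)$ equal one on $2U$. The functions $\chi c_l$ satisfy (4.9) with a new right side $e_l=\tilde f_l+\operatorname{div}\tilde f_l'$, where

$$\|\tilde f_l\|\lesssim X_U+F_U,\qquad\|\tilde f_l'\|\lesssim\epsilon X_U+F_U.$$

Let $\hat c_l$ be the Fourier transform of $\chi c_l$ in $y$. Then

$$-r_0|\xi|^2\hat c_{l+1}+2i(l+1)(\zeta\cdot\xi)\hat c_l=\hat e_l.$$

Fix $1\le l\le L$. If $2(l+1)|\zeta\cdot\xi|\ge r_0|\xi|^2$, use the equations with indices $l,\dots,L$ to express $\hat c_l$ through $\hat c_{L+1}$. Otherwise use those with indices $0,\dots,l-1$ to express it through $\hat c_0$. In either case all successive ratios have modulus at most one. Thus

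$$|\zeta\cdot\xi|\,|\hat c_l|\le|\xi|\big(|\hat c_0|+|\hat c_{L+1}|\big)+\sum_{i=0}^L|\hat e_i|.\tag{4.10}$$

Let $m_h$ be a standard mollifier in $y$ at scale $h\ll1/(jL)$. Then $|1-\hat m_h(\xi)|\le C\min(1,h|\xi|)$. Combining this with (4.7), (4.8) and (4.10) gives

$$\|c_l-m_h*c_l\|_{U}\lesssim F_U+(\epsilon+h)X_U.$$

Convolving (4.9) with $m_h$ gives

$$\|\zeta\cdot\nabla(m_h*c_l)\|_U\lesssim h^{-1}F_U+h^{-2}\epsilon X_U.$$

*Step 4: conclusion.* Use (4.8) to replace $c_l$ by $b_l$, and sum the squares over the cubes. For $1\le l\le L$ we obtain

$$\|\nu_l(b_l-m_h*b_l)\|+\|\nu_l\,\zeta\cdot\nabla(m_h*b_l)\|\lesssim h^{-1}F+(\epsilon+h+h^{-2}\epsilon)X.$$

For the operator $\mathsf D=\nu_l(\zeta\cdot\nabla)\nu_l^{-1}$, a direct computation gives

$$[\mathsf D^*,\mathsf D]=2(\log\nu_l)''(\zeta,\bar\zeta)=8(l-\tfrac12)j\ge1.$$

Hence $\|\nu_lu\|\le\|\nu_l\,\zeta\cdot\nabla u\|$ for compactly supported $u$. Apply this to $u=m_h*b_l$ and use (4.5). The result is

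$$X\lesssim h^{-1}F+(\epsilon+h+h^{-2}\epsilon)X.$$

Take $h$ to be a sufficiently large negative power of $j$, and $\epsilon\le h^3$. The last term is then absorbed. ∎

*Proof of Proposition 3.4.* We use the gradient estimate for Poisson's equation. At level $1/2$, the quantity $\|K\|+|z|\,\|\nabla K\|$ satisfies a bound of the form (3.2) for $2/3\le|y|\le7/4$ and small $|z|$. It is $O(|z|^{2-n})$ if, in addition, $|y|\ge3/2$.

Take $\epsilon=j^{-C_*-40}$ and $r_-=\epsilon e^{-4j-2}$. Put $v=\chi(y)\theta(z)K$, with the following cutoffs.

- $\chi$ is supported in $\{\psi>0,\ |y|<7/4\}$ and equals one where $\psi\ge1/j$ and $|y|\le3/2$.
- $\theta$ is supported in $r_-\le|z|\le\epsilon$ and equals one where $2r_-\le|z|\le\epsilon/2$.

Since $|\log r_-|\le5j$, (3.2) gives $[v]_{1/2}\le\exp(Cj^{22})\le e^L$ for large $j$.

We claim that the commutators of $\Delta_x$ and $\Delta_y$ with $\chi\theta$ contribute at most $\exp(C(\log j)^{22})$ to the right side of Lemma 4.6. They are supported in four regions.

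1. Where $|z|\ge\epsilon/2$, the claim follows from (3.2).
2. Where $|z|\le2r_-$, we have $w\le e^{-L}$. This dominates the growth $\exp(Cj^{22})$.
3. Where $0<\psi<1/j$, we have $r(y)\ge\epsilon/e$. Use the first argument if $|z|\ge\epsilon/e^2$, and the second otherwise.
4. In the remaining part $|y|\ge3/2$. There $w|z|(\|K\|+\|\nabla K\|)\le C|z|^{1/2}$, which is square integrable against $|z|^{-n}dz$.

The other terms in $\Delta_xv$ and $\Delta_yv$ are $V_1v$ and $V_2v$. Put $\alpha=1/(10L)$. Since $|z|\le\epsilon$ on the support, Lemma 4.6 and (3.1) give, for $a\ge1/2$ and large $j$,

$$[v]_{a+\alpha}\le Cj^{C_*}\epsilon\,\alpha^{-3/2}[v]_a+e^{C(\log j)^{22}}\le e^{-1}[v]_a+e^{C(\log j)^{22}}.$$

Iterating $L$ times yields $[v]_{3/5}\le\exp(C(\log j)^{22})$.

For $4/5<|y|<3/2$ we have $\psi>1/6$. Let $r=e^{-j/6}$. On the shell $r<|z|<2r$ we then have $v=K$ and $w=|z|^{n-3/2}$. By the Cauchy–Schwarz inequality,

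$$\int_{4/5<|y|<3/2}\int_{r<|z|<2r}\|K\|_{3/5}\,dz\,dy\le Cr^{3/2}e^{C(\log j)^{22}}\le C'r^{5/4}.$$

As $j$ varies, these shells cover a punctured neighbourhood of $z=0$. Summing over them gives (3.3). ∎

## References

[1] G. Alessandrini, S. Vessella, Lipschitz stability for the inverse conductivity problem, *Adv. Appl. Math.* 35 (2005).

[2] N. Burq, Décroissance de l'énergie locale de l'équation des ondes pour le problème extérieur et absence de résonance au voisinage du réel, *Acta Math.* 180 (1998).

[3] B. Canuto, O. Kavian, Determining coefficients in a class of heat equations via boundary measurements, *SIAM J. Math. Anal.* 32 (2001).

[4] M. Choulli, Y. Kian, Logarithmic stability in determining the time-dependent zero order coefficient in a parabolic equation from a partial Dirichlet-to-Neumann map, *J. Math. Pures Appl.* 114 (2018).

[5] M. Choulli, Y. Kian, E. Soccorsi, Stable determination of time-dependent scalar potential from boundary measurements in a periodic quantum waveguide, *SIAM J. Math. Anal.* 47 (2015).

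[6] L. Ehrenpreis, A new proof and an extension of Hartogs' theorem, *Bull. Amer. Math. Soc.* 67 (1961).

[7] A. Elayyan, V. Isakov, On uniqueness of recovery of the discontinuous conductivity coefficient of a parabolic equation, *SIAM J. Math. Anal.* 28 (1997).

[8] G. Eskin, Inverse problems for the Schrödinger equations with time-dependent electromagnetic potentials and the Aharonov–Bohm effect, *J. Math. Phys.* 49 (2008).

[9] A. Feizmohammadi, An inverse boundary value problem for isotropic nonautonomous heat flows, *Math. Ann.* 388 (2024).

[10] A. Feizmohammadi, Y. Kian, G. Uhlmann, Partial data inverse problems for reaction-diffusion and heat equations, preprint (2024).

[11] S. Filippas, C. Laurent, M. Léautaud, Unique continuation for Schrödinger operators with partially Gevrey coefficients, preprint (2024).

[12] S. Foschiatti, R. Gaburro, E. Sincich, Stability for the Calderón's problem for a class of anisotropic conductivities via an ad hoc misfit functional, *Inverse Problems* 37 (2021).

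[13] L. Hörmander, *Linear Partial Differential Operators*, Springer, 1963.

[14] V. Isakov, Completeness of products of solutions and some inverse problems for PDE, *J. Differential Equations* 92 (1991).

[15] A. Katchalov, Y. Kurylev, M. Lassas, N. Mandache, Equivalence of time-domain inverse problems and boundary spectral problems, *Inverse Problems* 20 (2004).

[16] OpenAI, Smooth anisotropic uniqueness in the Calderón problem from one boundary patch, preprint (September 2026), github.com/openai/math.

[17] L. V. Ovsyannikov, A singular operator in a scale of Banach spaces, *Dokl. Akad. Nauk SSSR* 163 (1965).
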